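\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cK{{\cal K}}
\def\cN{{\cal N}}
\def\cV{{\cal V}}
\def\cE{{\cal E}}
\def\fg{{\mathfrak g}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\fu{{\mathfrak u}}
\def\dd{{\rm d}}
\def\vt{\vartheta}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Classification of quadratic maximal superintegrability\\[4pt]
on $N$-dimensional conformally flat spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
\noindent
All real potentials on the $N$D sphere, Euclidean and hyperbolic spaces that admit $2N-1$ functionally independent integrals of degree at most two in the momenta are determined, for every $N\ge3$. More generally, all conformally flat Riemannian metrics whose geodesic flow has this property are found. The result is local and assumes neither separability, nor non-degeneracy, nor any free parameter in the potential. There are four explicit families. One of them consists of oscillators whose frequencies are fixed by additive relations, and it contains systems that lie outside the classical 3D list. The proof continues the potential to the complex conformal sphere and shows that its singularities lie on hyperplane sections.
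\end{abstract}

\bigskip

\noindent
Potentials with the maximal number of quadratic integrals were first listed for the plane in~\cite{Fris}, and their classification on the 2D spaces of constant curvature is complete~\cite{KKPM}. Lists for the 3D spaces were obtained through separation of variables in~\cite{Evans,GPS}. Without separability, the 3D conformally flat systems have been classified when they are non-degenerate, that is, when the potential belongs to a family with the largest possible number $N+2$ of parameters~\cite{KKM,CK}. With one parameter fewer the problem has remained open even in 3D~\cite{EM}. For arbitrary $N$ there are structure equations for systems with $N+2$ or $N+1$ parameters~\cite{KSV,NV}, constructions from Frobenius algebras~\cite{Vollmer}, and a classification of the potentials that depend only on the ratio of two Einstein scales~\cite{GGK}.

The basic example is the Smorodinsky--Winternitz potential on the unit sphere of $\R^{N+1}$,
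\begin{equation}
{\cal U}=\sum_{i=0}^N\frac{\beta_i}{x_i^2}.
\label{sw}
\end{equation}
Ballesteros, Herranz, Santander and Sanz-Gil~\cite{BHSS} gave its $2N-1$ integrals for all $N$ and all values of the curvature. They proposed it as one solution to the problem of finding the potentials that keep the geodesic motion maximally superintegrable. In this paper we find all the solutions with quadratic integrals, for every $N\ge3$.

In conformally flat coordinates a natural Hamiltonian is ${\cal H}=|p|^2/\Omega+{\cal U}$, and its level ${\cal H}=\cE$ is the zero level of
\begin{equation}
H=|p|^2+V,\qquad V=\Omega\,({\cal U}-\cE).
\end{equation}
An {\em integral} of $V$ is a polynomial in the momenta, taken modulo $H$, that is constant on the trajectories in $H=0$. Momenta may be complex, so the sign of $V$ is irrelevant, and $|p|^2$ always denotes the complex bilinear square. We call $V$ {\em quadratically superintegrable} if it has $2N-2$ integrals of degree at most two that are functionally independent on $H=0$. For $V<0$ this means that the geodesic flow of $-V|\dd x|^2$ has $2N-1$ such integrals. Even and odd parts are conserved separately and a linear integral can be squared, so we need only consider $F=K+W$ with $K$ a quadratic form in $p$. With $\{f,g\}=f_x\cdot g_p-f_p\cdot g_x$ the conditions on $F$ are
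\begin{equation}
\{K,|p|^2\}=\varpi\,|p|^2,\qquad \{W,|p|^2\}=K_p\cdot\dd V+\varpi V,
\label{bd}
\end{equation}
where $\varpi$ is linear in $p$. If $K$ is read as a symmetric operator, the second one is $\dd W=K\,\dd V+\frac12V\varpi$.

These notions are conformally invariant. Let $\SS$ be the complex projective quadric $\langle X,X\rangle=0$ of the ambient space $\R^{N+1,1}$, and put $\ell_a=\langle a,X\rangle$. A potential $V$ is a function on the null cone, homogeneous of degree $-2$. For real $a$ the section $\ell_a=1$ is $\mathbf S^N$, $\mathbf E^N$ or $\mathbf H^N$ according as $a$ is time-like, null or space-like. For complex $a$ we call the hypersurface $\ell_a=0$ of $\SS$ a {\em mirror} if $a$ is not null, and a {\em cone} with vertex $a$ if it is. The trajectories of $|p|^2=0$ run along the lines of $\SS$. They form a symplectic manifold $\cN$ of dimension $2N-2$, whose points are the bivectors $L=(J_{AB})$ of the totally null planes. The $J_{AB}$ generate $so(N+2,\C)$ and satisfy the Pl\"ucker relations and $\sum_AJ_{AB}J_{AC}=0$. The leading part of an integral, modulo $|p|^2$, is a conformal Killing tensor and hence a polynomial function on $\cN$~\cite{Eastwood}.

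We now describe the potentials. Divide a system of orthonormal coordinates into single blocks $(x)$ and double blocks $(x,y)$. A {\em block potential} is a sum $U=\sum_aU_a$ over the blocks, where respectively
\begin{equation}
U_a=\frac{\beta_a}{x^2},\qquad
U_a=\frac1{y^2}\Bigl(\beta_a+\frac{\alpha_a\,x}{\sqrt{x^2+y^2}}\Bigr).
\label{block}
\end{equation}
The coordinate $x$ of a single block and the coordinate $y$ of a double block are the {\em barrier coordinates}. A single coordinate with $\beta_a=0$ is {\em free}. We call $U$ {\em admissible} if it has a free coordinate or has no double block. Consider the following real potentials; the last three are written in a Euclidean chart, with $r=|x|$.

\begin{itemize}
\item[(I)] $V=U(X)$, with $U$ admissible on the complexified ambient space. Each of the $N+2$ coordinates is real or imaginary, except possibly for two complex conjugate single ones.
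\item[(II)] $V=c+\alpha/r+U(x)$, where $x_1$ is free.
\item[(III)] $V=c+\gamma x_1+U(x)$, where $x_1$ is free if $\gamma\ne0$.
\item[(IV)] $V=c+\sum_i\bigl(\lambda\omega_i^2|x^{(i)}|^2+U^{(i)}(x^{(i)})\bigr)$, where $x=(x^{(1)},x^{(2)},\dots)$ is an orthogonal splitting, the $\omega_i$ are distinct and positive, and each $U^{(i)}$ is admissible. Call a relation $\omega_i+\omega_j=\omega_k$ {\em allowed} if $U^{(k)}$ has a free coordinate and, when $i\ne j$, so do $U^{(i)}$ and $U^{(j)}$. The allowed relations that hold must determine the frequencies up to a common factor.
\end{itemize}

The potential (\ref{sw}) belongs to (I). To write the integrals, let $J_{xy}=xp_y-yp_x$ and $\partial_\theta=x\partial_y-y\partial_x$. For two blocks $a,b$, and for a double block $a=(x,y)$ and a free coordinate $z$, put
\begin{gather}
C_{ab}=\sum_{A<B\ {\rm in}\ a\cup b}J_{AB}^2+(|x_a|^2+|x_b|^2)(U_a+U_b),\nonumber\\
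C_a=J_{xy}^2+(x^2+y^2)U_a,\qquad M_a=J_{xy}J_{yz}+\tfrac12yz\,\partial_\theta U_a .
\label{ang}
\end{gather}
In (II) we add
\begin{equation}
(x\cdot p)p_1-x_1\Bigl(|p|^2+U+\frac{\alpha}{2r}\Bigr).
\label{i2}
\end{equation}
In (III) we add the energies of the blocks and, with $x=(x_1,x')$,
\begin{equation}
M_a'=J_{xy}p_y-\tfrac12y\,\partial_\theta U_a,\qquad
(x'\cdot p')p_1-x_1(|p'|^2+U)+\tfrac14\gamma|x'|^2 .
\label{i3}
\end{equation}
The last one is used only if $\gamma\neq0$, and then it replaces the functions (\ref{ang}) that involve $x_1$. In (IV) we take (\ref{ang}) inside each $x^{(i)}$ and the energies of the blocks. For an allowed relation with $i\ne j$ or $i=j$ we add respectively
\begin{gather}
\omega_ix_ip_jp_k+\omega_jx_jp_ip_k-\omega_kx_kp_ip_j+\lambda\omega_i\omega_j\omega_kx_ix_jx_k,\nonumber\\
(x^{(i)}\!\cdot p^{(i)})p_k-x_k\bigl(|p^{(i)}|^2+U^{(i)}-\lambda\omega_i^2|x^{(i)}|^2\bigr),
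\label{i4}
\end{gather}
where $x_l$ denotes a free coordinate of $U^{(l)}$.

\stat{Proposition 1}{The potentials (I)--(IV) are quadratically superintegrable.}

\pf Conservation is checked from (\ref{bd}). For $M_a$ and $M'_a$ it reduces to the equation $f''\sin\theta+3f'\cos\theta-2f\sin\theta=0$ for $f=(x^2+y^2)U_a$. The functions (\ref{ang}) commute with $|p|^2+U$, $x\cdot p$ and $|x|^2$. So they survive the addition of a radial potential, and in case (I) they descend to the null cone.

For independence it suffices, by taking large momenta, that the kinetic parts determine a generic point of $\cN$ up to finitely many choices. Let $U$ be admissible, and let $z$ be a single coordinate, free if there are double blocks. The kinetic parts of $C_{az},C_a,M_a$ determine the vector $Y=(J_{zA})$ and the $J_{xy}$ of the double blocks. Write the bivector as $(e_z+Z)\wedge Y$, with $Z_a=t_aY_a+Z_a^\perp$ in each block. Then $Z_a^\perp$ is known, and the kinetic part of $C_{ab}$ is $(t_a-t_b)^2|Y_a|^2|Y_b|^2$ plus known terms. Hence the bivector is determined, which settles (I).

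In (II) we have $(x\cdot p)^2=-\sum_{i<j}J_{ij}^2$ on $\cN$. So (\ref{i2}) gives $p_1$, and this fixes the null vector $p$ in the plane of $(J_{ij})$. In (III) the energies, $C_a$ and $M'_a$ give $p$. The computation above with $Y=p$, $Z=x$, together with (\ref{i3}), then gives $x$ modulo $p$. In (IV) the angular momenta and energies determine the free motion of each $x^{(i)}$ up to a time shift $t_i$. The shifts change the kinetic part of (\ref{i4}) by a non-zero multiple of $\omega_it_i+\omega_jt_j-\omega_kt_k$, so all the $t_i$ are equal. \fin

Our main result is the converse.

\stat{Theorem 2}{Let $N\ge3$, and let $V$ be a smooth real quadratically superintegrable potential on an open subset of $\R^N$. Then, near a generic point and after a real conformal transformation, $V$ is one of the potentials (I)--(IV).}

Thus the conformally flat Riemannian metrics with $2N-1$ independent quadratic integrals are, locally, exactly the metrics $|V|\,|\dd x|^2$ with $V$ in this list. For constant curvature the theorem reads as follows.

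\stat{Corollary 3}{For $N\ge3$, the real potentials with $2N-1$ functionally independent integrals of degree at most two are, locally and up to isometries and additive constants:

\noindent
(i) on the unit sphere $\mathbf S^N$, the admissible $U(x_0,\dots,x_N)$, and $\alpha x_0/\sqrt{1-x_0^2}+U(x_1,\dots,x_N)$ where $U$ has a free coordinate;

\noindent
(ii) on $\mathbf E^N$, the potentials (II), (III) and (IV);

\noindent
(iii) on $\mathbf H^N=\{\ell=1\}$, the functions $\ell^2V$ with $V$ in (I)--(IV), where $\ell$ is a real space-like barrier coordinate that is not counted as free.}

Only Theorem 2 needs a long proof. We first continue $V$ to $\SS$ and set up the tools (Lemmas 4--7). We then show that all singularities are mirrors or cones (statements 8--11). Finally we recover $V$ from its singularities (statements 12--14).

Fix $V\neq0$ as in the theorem. Let $\cK$ be the complex span of the kinetic parts of its quadratic integrals, modulo $|p|^2$. Let $\cV$ be the sheaf of holomorphic potentials for which (\ref{bd}) has a solution $W$ for every $K\in\cK$. The prolongation in part (iii) below is the one used in~\cite{KKM,KSV}.

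\stat{Lemma 4}{(i) A local self-map of $H=0$ that preserves $x$ and all the $F$ is $p\mapsto\pm p$. (ii) At a generic point, the only symmetric operators commuting with all $K\in\cK$ are scalar. (iii) $V$ is analytic at generic points, and $\cV$ is the sheaf of flat sections of a rational connection on $\SS$.}

\pf (i) The common levels of the $F$ are the trajectories. So the map sends a trajectory to a trajectory over the same curve, and the two velocities are parallel.

(ii) Assume $V<0$. The commutant is defined by real linear equations. A non-scalar real symmetric element has a proper eigenspace, and the reflection in this eigenspace contradicts (i).

(iii) The closedness of $K\dd V+\frac12V\varpi$ expresses $[K,\nabla^2V]$ through $V$ and $\nabla V$. By (ii) the trace-free Hessian is a combination of $V$ and $\nabla V$ with rational coefficients. Its divergence gives the gradient of the Laplacian, so the system closes on $V$, $\nabla V$ and the Laplacian of $V$. The remaining equations and the integrability conditions cut out a rational flat subbundle. \fin

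Let $\Delta\subset\SS$ be the union of the irreducible hypersurfaces at whose generic points some branch of some element of $\cV$ is not holomorphic. It is algebraic and invariant under conjugation, and $\cV$ is a local system on its complement. Independence is an open condition, so a generic real element of $\cV$ is quadratically superintegrable. For such an element let $\cA$ be the algebra generated by the $F$, and $\cB\subset\C[\cN]$ the graded algebra of leading parts of elements of $\cA$. It is real, that is, invariant under conjugation.

Call a graded subalgebra of $\C[\cN]$ {\em big} if it contains $2N-2$ independent functions. The elements of $\cA$ of degree at most $2k$ span a space of dimension at least $\binom{k+2N-2}{k}$, and hence so do those of $\cB$. The order of growth of a graded subalgebra equals its transcendence degree~\cite{KK}. Therefore $\cB$ is big, even if the $K$ themselves were dependent. Poincar\'e's perturbation argument now applies.

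\stat{Lemma 5}{If all elements of $\cV$ and all the corresponding $W$ are single-valued along a closed path in a line of $\SS$, then $\oint V\dd t=0$ along it for all $V\in\cV$.}

\pf By linearity take $V$ generic. The period is a local function $I$ on $\cN$, homogeneous of degree $-1$. Follow the trajectories of $|p|^2+\epsilon V=0$ along the path. The term of order $\epsilon$ in the return map is a constant multiple of the Hamiltonian field of $I$. This map preserves $G_d+\epsilon G_{d-2}+\cdots$ for each $G=G_d+G_{d-2}+\cdots$ in $\cA$. So $I$ commutes with $\cB$. It is therefore constant, and thus zero. \fin

We shall also pass to limits, in the spirit of~\cite{Ziglin}. Call a potential {\em rich} if, for every $k$, its even integrals of degree at most $2k$ span a space of dimension at least $\binom{k+2N-2}{k}$. As above, it then has $2N-2$ independent integrals of some degree. These integrals are the Killing tensors of $V|\dd x|^2$, and the Killing equation has finite type. So, where $V\ne0$, richness is a set of polynomial identities among the Taylor coefficients. It holds for all elements of $\cV$, and it is preserved by analytic continuation, rescalings and limits.

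\stat{Lemma 6}{A potential $f(x_1)$ is not rich if $f=e^{x_1}$ or if $f$ has a non-degenerate critical point.}

\pf Suppose it is rich. The operator $\delta=p'\cdot\partial_{x'}$ maps integrals to integrals. It is locally nilpotent, because leading parts are polynomial in $x$, and by independence it does not kill every integral. Choose $G$ with $\delta G\ne0$ and $\delta^2G=0$. Then $G/\delta G$ is an integral that increases by $2t$ under $x'\mapsto x'+2tp'$. Hence the time $\int\dd x_1/\sqrt{\cE-f}$ between two fixed values of $x_1$ is algebraic in $\cE=-|p'|^2$. For the exponential it is a logarithm. Across a non-degenerate critical point it has a logarithmic singularity at the critical value. \fin

Next we need formal solutions at a generic point of an algebraic hypersurface $D=\{s=0\}$. Let $y$ be coordinates on $D$, with momenta $\pi$, and put $\vt=s\partial_s$ and $P=sp_s$. The Levelt--Turrittin theorem with parameters~\cite{Malgrange} gives a full system of formal solutions $(V,W)$. They are finite sums of terms $e^\phi s^\alpha(\log s)^j\hat f$, where $\phi$ is a polynomial in $s^{-1/q}$ without constant term, $\hat f$ is a power series in $s^{1/q}$, and the coefficients are holomorphic in $y$. If no exponential occurs the series converge. Differentiation with respect to the symbol $\log s$ preserves solutions. By the uniqueness of Picard--Vessiot extensions~\cite{PS} we may identify actual with formal solutions, keeping all their algebraic differential relations. In particular $\cB$ is unchanged.

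Order $\C$ and the space of holomorphic functions of $y$ as rational vector spaces, with the usual order on $\R$. For a monomial $\fm=e^\phi s^\alpha(\log s)^j$ declare $\fm\succ1$ when the first non-zero coefficient of
\[
-\vt\log\fm=-\vt\phi-\alpha-j/\log s
\]
is positive, the terms being read from the highest pole downwards. This orders the monomials, and so defines a valuation on the field of formal expressions. The elements $\preceq1$ form a ring, and {\em reduction} means passing to its quotient by the elements $\prec1$. Both sets are stable under $\vt$ and $\partial_y$.

If $D$ is not null, choose coordinates with $|p|^2=p_s^2+h(\pi)$ and put $\varepsilon=2$. If $D$ is null, choose them with $|p|^2=2p_s\pi_t+h(\pi)$, where $t$ is one of the $y$, and put $\varepsilon=1$. The form $h$ has holomorphic coefficients. Set $Q=s^\varepsilon|p|^2$ and $\hat V=s^\varepsilon V$. Division by $Q$, or by $Q+\hat V$, gives each polynomial in the momenta a {\em normal form} with no monomial divisible by $P^2$, respectively $P\pi_t$. We call $G\in\C[\cN]$ {\em logarithmic} along $D$ if it has a representative that is a polynomial in $(P,\pi)$ with holomorphic coefficients. Its normal form is then such a representative.

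\stat{Lemma 7}{If $\cK$ is logarithmic along $D$, then so is $\cB$.}

\pf Suppose that $G\in\cA$ has a leading part $G_d$ that is not logarithmic. The polynomial $\tilde G=\sum_jG_{d-2j}(-Q/\hat V)^j$ commutes with $Q/\hat V$. Let $\fm$ be the largest monomial in its coefficients with respect to $(P,\pi)$, and $\fu$ the leading monomial of $\hat V$. Put $G'=\tilde G/\fm$ and $Q'=\fu Q/\hat V$. Then
\begin{equation}
\{G',Q'\}+G'\{\log\fm,Q'\}-Q'\{G',\log\fu\}=0 .
\label{star}
\end{equation}
Take $G_d$ in normal form. Division gives $\tilde G=G_d+QR$ with $G_d,R\preceq\fm$, so $\fm\succeq s^{-1}$. Poles of $G_d$ arise only from $p_s=P/s$, and the reduction of $Q$ is divisible by $P$. Hence the reduction of $G'$ vanishes at $P=0$, to some order $n\ge1$. Divide (\ref{star}) by the larger of the leading monomials of $\vt\log\fm$ and $\vt\log\fu$, and reduce. The coefficient of $P^{n+\varepsilon-1}$ shows that the leading terms of $\varepsilon\,\vt\log\fm$ and $n\,\vt\log\fu$ cancel. Therefore $\hat V\prec1$.

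Now take $K$ in normal form. We have $\{K,Q\}=\varpi'Q$ with $\varpi'$ logarithmic, so $\{W,Q\}=\varpi'\hat V-\{K,\hat V\}\prec1$. The coefficient of $P$, respectively $\pi_t$, in $\{W,Q\}$ is $2\vt W$ plus multiples of $s\partial_yW$. It would be $\succeq1$ if $W\succ1$. So every $F$ has coefficients $\preceq1$, and so has the normal form of every element of $\cA$. The top-degree part of the normal form of $G$ is $G_d$, which is thus logarithmic. \fin

Logarithmic hypersurfaces are very rare. The first half of the next proof uses the pair of involutions at a glancing point, as in~\cite{Melrose}.

\stat{Proposition 8}{Let a big real algebra be logarithmic along a germ of hypersurface $D$. Then $D$ lies in a mirror whose reflection fixes every element of the algebra, or in a cone with real vertex. There are finitely many such mirrors and at most one such cone.}

\pf Suppose that $D$ is not null. On the manifold $\{s=0,\ |p|^2=0\}$ the elements of the algebra are invariant under $\sigma_1:p_s\mapsto-p_s$. If $D$ is not totally umbilic, then, since $N\ge3$, some line has simple tangency with it. Near that point the elements are also invariant under the involution $\sigma_2$ that exchanges the two intersections of a line with $D$. Both involutions fix $\{p_s=0\}$, but $\sigma_1$ fixes $y$ while $\sigma_2$ moves it to first order in $p_s$. So $\sigma_1\sigma_2$ has a non-trivial unipotent differential and infinite order. It cannot preserve a generically finite map. Thus $D$ lies in a mirror, and $\sigma_1$ is the action of the reflection on lines. A generically finite map has finitely many symmetries, so the mirrors are finite in number.

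Suppose that $D$ is null. Its generators form a Lagrangian submanifold $\Lambda\subset\cN$, invariant under scaling. A logarithmic $G$ of degree $d$ vanishes to order $d$ along $\Lambda$, because $P$ and $\pi$ vanish on the conormal bundle. By reality the same holds along $\bar\Lambda$. A line $L$ contains a real point exactly when $\langle L,\bar L\rangle=0$, and this point is unique. If all generators have one, these points generically form a real manifold of some dimension $k$, to which the generators are normal. Counting real dimensions gives $2(N-2)\le k+2(N-k-2)$. So $k=0$ and $D$ lies in a real cone.

Otherwise $\langle L,L'\rangle\ne0$ for generic $L\in\Lambda$ and $L'\in\bar\Lambda$. The two lines then belong to one ruling of a quadric surface, which is a conic in the space of lines. On this conic $G$ is a binary form of degree $2d$ with two zeros of order $d$. So all elements of the same degree are proportional on it, and we have a contradiction once these conics are shown to fill an open set. The same argument excludes two real cones: with vertices $0$ and $\infty$, the conics are the pencils of parallel lines in the planes through the origin, and these contain a generic line.

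Take $L'=\bar L$, and let $\Pi$ be the null plane of $L$. Then $\Pi+\bar\Pi$ is the complexification of a Euclidean $\R^4$, with Lorentzian complement $S$. The $sl(2)$ generated by $L$ and $\bar L$ grades the Lie algebra as $\fg_{-2}\oplus\dots\oplus\fg_2$, with $\fg_2=\C L$ and $\fg_1=\Pi\wedge S_\C$. The tangent space of $\Lambda$ is $\C L\oplus\fl$, with $\fl$ Lagrangian in $\fg_1$. The conics are $\tau\mapsto\exp(\tau\,{\rm ad}L')L$. Differentiating in $L,L',\tau$ shows that they fill an open set if
\[
\fl_0=\fl\cap[L,\bar\fl\,]
\]
vanishes. This space is the kernel on $\fl$ of the Levi form of $\log\langle L,\bar L\rangle$, which is $\langle A,\bar A\rangle/\langle L,\bar L\rangle$.

Assume that $\fl_0\ne0$ at generic points. As the kernel of a closed form it is tangent to a foliation. Map a leaf to the symmetric space of Euclidean four-planes by $L\mapsto\R^4$. The tangent space $\mathfrak t$ of the image has complexification $\fl_0\oplus\bar\fl_0$. It is null for the Killing form, and invariant under the parallel quaternionic structure $I_1,I_2,I_3$ given by the above $sl(2)$. As in~\cite{Gray}, the second fundamental form $b$, with values in the normal quotient, satisfies $I_1I_2\,b(A,B)=b(I_1A,I_2B)=I_2I_1\,b(A,B)$, and so vanishes. Hence $\mathfrak t$ is a Lie triple system. The ambient Killing form vanishes on the algebra $\mathfrak t+[\mathfrak t,\mathfrak t]$, which is solvable by Cartan's criterion and stays solvable when $I_1$ is adjoined. By Lie's theorem $\mathfrak t=[I_1,\mathfrak t]$ consists of nilpotent matrices. In $so(N+1,1)$ these are the null rotations, so $\mathfrak t$ contains a non-zero $a\wedge n$ with $a\in\R^4$ and $n\in S$ null. It follows that $\fl\supset\Pi\wedge n$. But $\fl$ and $S$ have the same dimension, and the variation $X\wedge n$ does not move the point $X\in\Pi$. So the generators cannot sweep out a hypersurface. This contradiction shows that $\fl_0=0$. \fin

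Let now $D$ be a component of $\Delta$. The principal symbol of the equations for $V$ is $K\xi\wedge\xi$. By Zerner's theorem~\cite{Zerner}, a holomorphic solution on ${\rm Re}\,s>0$ extends across a non-characteristic boundary point. Hence $\dd s$ is an eigenvector of every $K$ along $D$. If $D$ is not null, this says that $\cK$ is logarithmic. If $D$ is null, the normal form is
\begin{equation}
K=\kappa\,s\,p_s^2+s\,p_s\,b(\pi)+c(\pi),
\label{null}
\end{equation}
and we say that $D$ has {\em Coulomb type} when $\kappa|_D\ne0$ for some $K$. So $\Delta$ consists of mirrors, of at most one logarithmic cone, which is real, and of components of Coulomb type. From now on a mirror means one contained in $\Delta$.

\stat{Lemma 9}{The vectors $\nu$ of the mirrors are orthogonal to each other and to the vertex of the logarithmic cone, and $\ell_\nu^{-2}\in\cV$. Near a generic point of a mirror, each element of $\cV$ is a constant multiple of $\ell_\nu^{-2}$ plus a holomorphic element. A holomorphic element that vanishes on the mirror is zero.}

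\pf Each $K$ is even under the reflection. By $\sum_AJ_{AB}J_{AC}=0$ it is a quadratic form in the generators of $so(\nu^\perp)$. So it is a Killing tensor of $|\dd x|^2/\ell_\nu^2$, which means that $\ell_\nu^{-2}\in\cV$. The reflection must fix the unique logarithmic cone. The product of the reflections in two distinct non-orthogonal mirrors is unipotent, or is a rotation through an angle outside $\pi\mathbb Z$. A plane rotation acts on the tensors $K$ with weights at most two, so in both cases every $K$ is invariant under a one-parameter group, and hence under all reflections of the pencil. A fixed hypersurface of one of them passes through a generic point. Its normal is a non-null common eigenvector, against Lemma 4(ii).

Use a flat chart with $\ell_\nu=s$. Expand a formal solution at $(s\sigma,y+s\eta)$ in powers of $\sigma-1$ and $\eta$, divide by its leading term and reduce. The result is rich. This remains true if we first form linear combinations of solutions with formal coefficients frozen at $(s,y)$, because richness is an identity on the jets of $\cV$. A leading monomial $s^\alpha(\log s)^j$, combined with $s^{-2}$, gives $\sigma^\alpha+c\sigma^{-2}$ for any $c$. Lemma 6 forces $\alpha=0$ or $-2$. If $j>0$ we may assume $j=1$. Subtracting a multiple of the derivative in $\log s$ then gives $\sigma^\alpha(\log\sigma+c')+c\sigma^{-2}$, which Lemma 6 forbids. If the leading monomial contains $e^\phi$, the scale $1/\phi_s$ in place of $s$ gives an exponential, also forbidden. So the only leading monomials are $s^{-2}$ and $1$.

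Suppose that the reduction $a(y)$ of $\hat V$ is not constant for some, and hence for generic, $V$. Write $K=\mu P^2+2Pb(\pi)+c(\pi)$ as a Killing tensor for $Q=P^2+s^2|\pi|^2$. The terms in $P$ of $\{W,Q\}=\{\hat V,K\}$ show that $\vt W$ reduces to $b(\dd a)$. The terms in $\pi$ then give $\{a,c\}=0$ on $D$. The Killing equation at $P=0$ is $\{c,|\pi|^2\}=4b|\pi|^2$. Apply $\{a,\cdot\}$ to it three times, or twice if $|\dd a|^2\equiv0$. This gives $b(\dd a)=0$ on $D$. Thus $W\preceq1$, and the reductions of all the $F$ and of $Q+\hat V$ are invariant under $\pi\mapsto\pi+\tau\,\dd a$. The same follows for the normal forms of the elements of $\cA$, and so for their leading parts at $s=P=0$. Since $(y,\pi)$ are local coordinates on $\cN$, the algebra $\cB$ would not be big.

So $a$ is constant, and $V-a/s^2$ is zero or has leading monomial $1$. It contains no exponentials, non-integral powers or logarithms, since these would produce a solution with a forbidden leading monomial. \fin

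We turn to the components of Coulomb type. A non-degenerate submanifold $\Sigma$ of codimension two lies on exactly two null sheets $z=0$ and $w=0$, swept out by its null normals.

\stat{Lemma 10}{(i) Near a generic point of a component of Coulomb type, each element of $\cV$ is a sum of two elements $A_0$ and $s^{-1/2}A_1$, with $A_0,A_1$ holomorphic. If $A_1\neq0$ then $A_1|_D\ne0$.

\noindent
Suppose that both sheets through $\Sigma$ have Coulomb type, and work near a generic point of $\Sigma$.

\noindent
(ii) If $V\in\cV$ and $\sqrt{zw}\,V$ is holomorphic, then $V=0$.

\noindent
(iii) If $\Sigma$ is the complexification of a real submanifold, the monodromies around the two sheets coincide.}

\pf (i) For (\ref{null}), the coefficient of $p_s$ in $\varpi$ is $\kappa+O(s)$. So (\ref{bd}) gives
\[
2W_t=\kappa(2\vt+1)V+s\,{\cal D}_1V,\qquad W_s={\cal D}_1'V,
\]
where ${\cal D}_k,{\cal D}_k'$ denote operators of order $k$ in $\vt,\partial_y$ with holomorphic coefficients. Hence $\vt(2\vt+1)V=s\,{\cal D}_2V$. The only possible leading monomials are $1$ and $s^{-1/2}$, which proves (i). The $W$ have the same form.

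Choose $z$ and $w$ with null gradients, let $y$ be coordinates along $\Sigma$, and put $\sqrt z=\xi+i\eta$, $\sqrt w=\xi-i\eta$. By (i), Lemma 9 and Hartogs' theorem, all elements of $\cV$ and all $W$ are meromorphic in $(\xi,\eta,y)$.

(ii) Apply Lemma 5 to a line close to $\Sigma$ and a loop going twice around both branch points. Let $\sum_{i+j=k}a_{ij}z^iw^j$ be the lowest part of $\sqrt{zw}\,V$. The leading part of the period is a non-zero multiple of $\sum a_{ij}{\rm B}(i+\frac12,j+\frac12)\dot z^i(-\dot w)^j$, where B is Euler's function. As $N\ge3$, the ratio $\dot z:\dot w$ is arbitrary. So all $a_{ij}$ vanish.

(iii) Take $w=\bar z$. Otherwise some $V\ne0$ is odd in $\sqrt z$ and even in $\sqrt w$, and its conjugate has the opposite parities. The coefficient $\kappa$ is constant along the generators, so for some real $K$ it is not zero at our point. Rotate $z$ to make it real there, and remove the term $p_zp_w$ from $K$. The mixed normal and tangential components of $K$ vanish on $\Sigma$. Hence the parts of lowest degree in $(z,w)$ satisfy, up to a common constant factor,
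\[
\partial_wW_0=(2z\partial_z+1)V_0,\qquad \partial_zW_0=(2w\partial_w+1)V_0 .
\]
The compatibility condition is $\partial_\xi\partial_\eta(\sqrt{zw}\,V_0)=0$. So $V_0=(c_1\xi^m+c_2\eta^m)/(\xi^2+\eta^2)$ with $m$ odd. The only possible poles of $\sqrt{zw}\,V$ come from terms $c\,\ell_\nu^{-2}$, which have order two and degree $-2$ in $(z,w)$. Their order excludes $m\le-3$ and their degree excludes $m=-1$. Combining $V$ with its conjugate we can make $c_1=1$, $c_2=0$.

Dilate about our point, perturbing this combination to a generic element of $\cV$ by high powers of the scale. The limits of the subspaces of $\cA$ of bounded degree have the same dimensions, and consist of functions rational in $(\xi,\eta,y,p)$. So the generic trajectories of $V_0$ are algebraic curves. In a suitable time $\tau$ they satisfy
\[
\xi'^2=\cE\xi^2-\xi^m+C,\qquad \eta'^2=\cE\eta^2-C,\qquad y'=(\xi^2+\eta^2)\,v,
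\]
with constants $\cE,C$ and $v\ne0$. The function $e^{\sqrt\cE\tau}$ is algebraic in $\eta$. For $m\ge3$ this is impossible, since $\dd\tau$ is a holomorphic differential on the compact curve of $\xi$. For $m=1$, $y$ is a Laurent polynomial in $e^{\sqrt\cE\tau}$ plus $3\tau v/(8\cE^2)$, which is not algebraic. \fin

\stat{Proposition 11}{Every component $D$ of Coulomb type is a cone.}

\pf Let $N\ge4$. On a line with simple tangency to $D$, an element $s^{-1/2}A_1$ has a simple pole, against Lemma 5. So the second fundamental form of $D$ vanishes on null vectors. A generic hyperplane section of $D$ in a flat chart is then totally umbilic, of dimension $N-2\ge2$. It is a sphere or a plane, and the null hypersurfaces through it are cones.

Let $N=3$ and suppose that $D$ is not a cone. In the notation of Proposition 8, $S$ is a time-like line, so the Levi form of $\log\langle L,\bar L\rangle$ is negative. If $\langle L,\bar L\rangle$ never vanished, $\log(\langle L,\bar L\rangle/\|L\|^2)$ would be superharmonic and not constant on the compact curve of generators, for any Hermitian norm. So some generator has a real point, at which its conormal is $\dd z$ with $z=x_1+ix_2$. Only finitely many generators pass through this point. The nearby ones therefore sweep out a germ of surface whose tangent planes tend to $z=0$. Its equation is $z^k$ plus higher terms. This has non-zero winding number on a small real circle in each nearby plane $x_3={\rm const}$. Thus $D$ has infinitely many real points, and contains a real arc $\Sigma$. The arc is not circular, as $D$ is not a cone. By Lemma 10(ii) and (iii), $\Sigma$ lies in a mirror. This mirror is real, because two orthogonal conjugate mirrors have no real point.

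Take the mirror as the plane of $z$ and $w=\bar z$. Each $K$, as a quadratic form on $so(4,\C)$, is determined by its restriction to this plane,
\[
q(z)\,p_z^2+2h(z,w)\,p_zp_w+\tilde q(w)\,p_w^2 .
\]
Here $q,\tilde q$ have degree at most $4$, and $h$ has bidegree at most $(2,2)$. Along $\Sigma$ both null normals are eigenvectors of $K$ and the normal of the mirror is in its kernel. So $K$ kills the normal plane, and $(q,h,\tilde q)$ is proportional to $(\dot z^2,\dot z\dot w,\dot w^2)$. The Zariski closure of $\Sigma$ has bidegree $(k,k)$ with $k\ge2$. Hence the $K$ with $q=0$ span at most one dimension. Since $\dim\cK\ge4$, the $q$ span at least three.

Ratios of the $q$ equal ratios of the $\tilde q$ on $\Sigma$. They cannot generate $\C(z)$, as $k\ne1$. So the $q$ define a double covering of a conic, and after a M\"obius transformation they span $1,z^2,z^4$. Then $z^2=(aw^2+b)/(cw^2+d)$ on $\Sigma$. For $q=1$ we find
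\[
\tilde q=\Bigl(\frac{\dd w}{\dd z}\Bigr)^2=\frac{(aw^2+b)(cw^2+d)^3}{(ad-bc)^2\,w^2}.
\]
This is a polynomial of degree at most $4$ only if $ac=bd=0$. But then $z$ is proportional to $w^{\pm1}$ and $\Sigma$ is circular. \fin

In a flat chart centred at the vertex of a cone of $\Delta$, every $K$ has the form
\begin{equation}
K=(x\cdot p)(u\cdot p)+R+2(x\cdot p)Z+O(|x|^3),
\label{vertex}
\end{equation}
where $u$ is a vector, and $R$ and $Z$ are quadratic and linear in the rotations $J_{ij}$. Indeed, $x$ is an eigenvector of each homogeneous part of $K$ when $|x|^2=0$. The constant part is therefore scalar. The linear parts form two irreducible $O(N)$-modules, and the one containing $p_1J_{23}$ violates the condition. The relations on $\cN$ bring any quadratic part to the stated form. The cone is logarithmic exactly when $u=0$ for all $K$.

Call $E$ a {\em block plane} if it is spanned by two non-orthogonal vertices of Coulomb type and contains the vector $\nu$ of a mirror. Let $e,\nu$ be an orthonormal basis of $E$, and place the vertices at $0$ and $\infty$. Then $x\cdot p$ is proportional to $J_{e\nu}$. Using (\ref{vertex}) at both vertices and the invariance under the reflection, we obtain
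\begin{equation}
K=J_{e\nu}J_{\nu u}+R,
\label{bl}
\end{equation}
where $u\in E^\perp$ is proportional to the vector in (\ref{vertex}) and $R$ is quadratic in $so(E^\perp)$. As $u\ne0$ for some $K$, there is no second mirror in $E$. So $e$ and $\nu$ are real or imaginary when $E$ is real. By (\ref{ang}) and (\ref{bl}),
\[
B_E=\frac{\ell_e}{\ell_\nu^2\sqrt{\ell_e^2+\ell_\nu^2}}\in\cV .
\]

\stat{Proposition 12}{If there is no logarithmic cone, $\cV$ is spanned by the $\ell_\nu^{-2}$ and by the $B_E$ of real block planes. If there is one, place its vertex at infinity. Then $\cV$ is spanned by these and by functions $A$ and $A/|x-x_0|$, with $A$ entire and $x_0$ a real vertex of Coulomb type.}

\pf The intersection of two cones with non-orthogonal vertices is irreducible, and lies only in the hyperplanes of their pencil. Let $V\ne0$ be odd around both cones near this intersection. By Lemma 10(ii) it has a pole, so the vertices span a block plane $E$. A multiple of $B_E$ removes the pole, and so $V\in\C B_E$. With Lemma 10(iii) it follows that each non-real vertex $n$ spans a block plane with $\bar n$, and that the monodromy $T_n=T_{\bar n}$ is a reflection reversing $B_E$.

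We show that the monodromy group is abelian. Each $\C B_E$ is an invariant line. It suffices to treat the quotients of $\cV$ by all but one of the lines that belong to non-real vertices, since $\cV$ embeds in their sum. (If there are no such lines we treat $\cV$ itself.) Such a quotient is branched only along real cones and one pair $n,\bar n$. Any three of these vertices include a non-orthogonal pair. On a generic quadric surface in $\SS$ the cones therefore cut conics without triple points. The conics are transversal, except for simple tangencies when $N=3$ and a real vertex is orthogonal to $n$.

We use Zariski's argument (see~\cite{Nori}). Suppose that the monodromy around a conic commutes with the other local monodromy at each of its intersection points. Then it is a flat endomorphism on a neighbourhood of the conic. This neighbourhood contains a generic plane section, which carries the whole fundamental group, so the endomorphism is central. At a transversal point the condition holds. At a tangency we have $(TT_n)^2=(T_nT)^2$. If the real cone has Coulomb type then $T^2=1$, so $TT_nT$ and $T_n$ are commuting reflections reversing $B_E$, and are equal. There remains a tangency with the logarithmic cone. In that case the monodromies of the real cones of Coulomb type are still central. The quotient by them comes from the fundamental group of $\C^3\setminus\{zw=0\}$, and is generated by $T_n=T_{\bar n}$. It is cyclic, so the group is again abelian.

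Thus $\cV$ is spanned by elements that are even or odd around each cone of Coulomb type. One that is odd around a non-real cone, or around two real ones, is a multiple of some $B_E$. One that is odd around exactly one cone has no pole on the mirrors, since the constant of Lemma 9 would change sign along the mirror. From an even one we remove the poles by subtracting multiples of the $\ell_\nu^{-2}$. If there is a logarithmic cone, what remains has the stated form. If there is none, $V$ or $\ell_nV^2$ is a holomorphic section of a negative line bundle on $\SS$, and vanishes. \fin

\stat{Lemma 13}{Suppose that there is a logarithmic cone, at infinity. Then the functions $A$ above are polynomials, $1\in\cV$, and every polynomial in $\cV$ has degree at most two.}

\pf Consider formal solutions along the hyperplane at infinity of projective space, with $s=1/r$, $Q=r^2|p|^2$ and $\hat V=r^2V$. Suppose that an exponential occurs. Choose the order so that the leading monomial $\fu$ of the generic $\hat V$ contains $e^\phi\succ1$. For $G\in\cA$, the monomial $\fm$ in (\ref{star}) contains some $e^\psi\succeq1$. Let $\phi_0,\psi_0$ be the terms of $\phi,\psi$ with the highest pole that occurs in either. Write the reduction of $G'$ as $Q^ng$, with $g$ prime to $Q$. Then (\ref{star}) gives
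\[
g\,\{\psi_0+n\phi_0,Q\}=Q\,\{g,\phi_0\}.
\]
Since $Q$ is irreducible, $\psi_0+n\phi_0=0$. Positivity gives $\psi_0=0$ and $n=0$, and then $\{g,\phi_0\}=0$. As $n=0$, $\fm g$ represents the part of $G_d$ of highest degree in $x$. These parts span a big real algebra, which is thus logarithmic along the generic level sets of $\phi_0$. This contradicts Proposition 8. So the singularity is regular, and each $A$ is a polynomial.

By (\ref{vertex}) at infinity, $K$ has degree at most two in $x$, with quadratic part $R+2(x\cdot p)Z$. If $Z=0$ for all $K$, they are Euclidean Killing tensors and $1\in\cV$. Since the cone belongs to $\Delta$, some real $A$ or $A/|x-x_0|$ in $\cV$ is not zero. Write its top part as $r^{\mu-2}a$, with $\mu>0$ and $a$ smooth on the real unit sphere. The top part of (\ref{bd}) is the equation
\[
\dd(Za)=\mu^2aZ+\mu R\,\dd a
\]
on that sphere. Normalize the maximum of $a$ to $1$, and let $-M$ be the Hessian there, diagonal with $M_i\ge0$. The equation gives $-MZ=\mu^2Z$, so $Z$ vanishes at this point. Its derivative $b$ is skew and satisfies $bM-Mb=\mu^2b-\mu RM$. Multiply by $M$ on the left and take the skew part:
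\[
\bigl((M_i-M_j)^2+\mu^2(M_i+M_j)\bigr)\,b_{ij}=0 .
\]
If $M_i=M_j=0$ the previous equation gives $b_{ij}=0$ directly. So $b=0$ and $Z=0$.

Let $V_m$ be the top part of a real polynomial in $\cV$, of degree $m\ge1$. By dilation, $V_m-1$ is rich. Its integrals are polynomial in $x$, because each lower coefficient solves a conformal Killing equation with polynomial right-hand side. So the field of rational integrals on the rational variety $|p|^2+V_m=1$ has transcendence degree $2N-2$. Put $\theta=p\cdot\dd x$. The form $\dd\theta$ is defined over this field. The function field of a generic hyperplane section is a finite extension of it. The normalized trace of the restriction of $\theta$ is therefore a primitive $\theta'$ of $\dd\theta$ that vanishes on trajectories. A closed rational form on a rational variety can be written as
\[
\theta-\theta'=\dd f+\sum c_j\,\dd\log f_j
\]
with $f,f_j$ rational. Normalize the maximum of $V_m$ on the unit sphere to $1$. The ray through the maximum point carries a trajectory on which $\theta=\sqrt{1-r^m}\,\dd r$. Take a generic algebraic arc, with parameter $\epsilon$, through a point of this trajectory. The trajectories through the arc are algebraic in $(r,\epsilon)$. Restrict the identity to them and take the coefficient of $\epsilon^0$. It shows that $\int\sqrt{1-r^m}\,\dd r$ is elementary. By Chebyshev's theorem on binomial integrals, $m\le2$. \fin

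It remains to find the relative position of the singularities. Let $o$ be a vertex of a block plane, or a real vertex of Coulomb type when there is a logarithmic cone. Put $\ell_0=\ell_\nu$ in the first case, and let $\ell_0=0$ be the logarithmic cone in the second. In a suitable chart centred at $o$, (\ref{vertex}) holds with $Z=0$, and $K=R$ whenever $u=0$. Moreover $\cV$ contains $\ell_0^{-2}$, with constant leading term at $o$, and an element with leading term $1/r$, namely a multiple of $B_E$ or $1/r$ itself.

\stat{Lemma 14}{Let a branch of an element of $\cV$ have a leading homogeneous part $V_0$, of degree $\beta$, at $o$. Then either $V_0$ is a multiple of $1$ or of $1/r$, or $\beta=-2$ and $\partial_uV_0$ is a multiple of $r^{-3}$ for every $u$ that occurs.}

\pf The lowest part of (\ref{bd}) is
\[
\dd W_0=\tfrac14\,\partial_uV_0\,\dd(r^2)+\tfrac12(\beta+2)V_0\,\dd(u\cdot x).
\]
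This proves the claim for $\beta=-2$. Otherwise $V_0$ is a function of $r^2$ and $u\cdot x$. If it is radial, closedness gives $\beta(\beta+1)=0$. If it is not, $u$ is unique up to scale. Then a basis of $\cK$ has one element with $u\neq0$, and the others are of the form $R$. For these, $R\,\dd V_0$ is closed, has non-zero weight $\beta+2$ and has no radial component. So it vanishes, and $Rx=Ru=0$. Thus all the $F$ but one are constant on the conic cut by $H=0$ on the plane $p+\C x+\C u$. For small generic $x$, the remaining $F$ has a double pole at a point at infinity of this conic, because $(x\cdot p)(u\cdot p)$ has. It therefore takes a generic value at least twice. The conic does not contain $-p$, so this contradicts Lemma 4(i). \fin

\noindent
{\em Proof of Theorem 2.} Let $o$ be as above. By Lemma 14, an element of $\cV$ holomorphic at $o$ is a multiple of $\ell_0^{-2}$. So every mirror other than $\ell_0=0$ passes through $o$. Let $E'$ be a block plane not containing $o$, with basis $e',\nu'$. If its mirror were $\ell_0=0$, then $B_{E'}$ would be holomorphic at $o$ or have leading degree $-\frac12$, and both are excluded. So $\ell_{\nu'}(o)=0$. Also $\ell_{e'}(o)=0$, since otherwise one of $B_{E'}\pm\ell_{\nu'}^{-2}$ would be holomorphic at $o$. In the chart centred at $o$, all these $\ell_{\nu'}^{-2}$ and $B_{E'}$ are therefore homogeneous of degree $-2$. They depend on at most two coordinates, so Lemma 14 shows that $\partial_u$ kills them.

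Consequently the block planes and the remaining mirrors are mutually orthogonal, and if there is a block plane, some $u\ne0$ is orthogonal to all of them. When there is no logarithmic cone, Proposition 12 now gives case (I). Two orthogonal conjugate mirrors span a Lorentzian plane, so there is at most one such pair.

Suppose that there is a logarithmic cone. As $1\in\cV$, this cone passes through the vertices of each block plane. So its vertex is orthogonal to all block planes and mirrors. The mirrors are then real hyperplanes, and with a suitable origin the singular terms form a block potential $U(x)$. If there is a real vertex $o$ of Coulomb type, take it as the origin. By Lemma 14 the other elements in Proposition 12 reduce to $1$ and $1/r$, and $u$ provides a free coordinate. This is case (II).

Otherwise the given potential is $V=U+\Phi$, where $\Phi\in\cV$ is a polynomial of degree at most two. Its odd part with respect to a mirror lies in $\cV$, and vanishes by Lemma 9. For a block plane write $x=(z,w,x')$, and write the null cone as $zw+|x'|^2=X_+X_-$, our chart being $X_+=1$. The chart $w=1$ is centred at a vertex of the block plane and has coordinates $(x',X_\pm)$. In it a term $\Phi_k$ of degree $k$ becomes $\Phi_k/X_+^{k+2}$. The monomials $w^2$, $wx'$ and $w$ would give a leading degree below $-2$. So they are absent, as are their conjugates, and $\Phi=\lambda_Ezw+\Phi'(x')$. This is rational and homogeneous of degree $-2$ in the new chart, and so is $X_+^{-2}$. By Lemma 14 both are killed by $\partial_u$. Hence $u_+=0$ and
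\[
\lambda_Eu_-+\partial_{u'}\bigl(\Phi'-\lambda_E|x'|^2\bigr)=0 .
\]
If $\lambda_E\ne0$ then $u'\ne0$, and $u'$ provides a free direction in the same eigenspace of the Hessian of $\Phi$ as the block plane.

If $\Phi_2=0$ we are in case (III). If $\Phi_2\neq0$, the proof of Lemma 13 shows that the generic trajectories of $\Phi_2-1$ are algebraic. So the frequencies are non-zero and commensurable. After a translation in the free coordinates, $V$ has the form (IV) with admissible $U^{(i)}$. Only the condition on the relations is left.

Suppose that a vector $\omega'$, not proportional to $\omega$, satisfies all the allowed relations. Put $H'=\sum_i(\omega_i'/\omega_i)H_i$, where $H_i$ is the energy of $x^{(i)}$. The homogeneous parts of each $K$ are compatible with $\Phi_2$ and with $U$, so we may take $K$ homogeneous. First omit $U$.

\begin{itemize}
\item If $K$ has degree zero, it commutes with the Hessian, so $F$ commutes with each $H_i$.
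\item If $K$ has degree two, then $K\dd\Phi_2=0$ as in Lemma 14. So $K$ commutes with the Lie algebra generated by $|p|^2$ and $\Phi_2$, which contains each $H_i$.
\item If $K$ has degree one, $F$ is a sum of cubic resonant monomials, each belonging to a relation $\omega_i+\omega_j=\omega_k$. An eigenspace without a free coordinate is spanned by normals of mirrors, so $F$ is even in its variables. Hence only allowed relations occur.
\end{itemize}

\noindent
In all cases $\{F,H'\}=0$. When $U$ is restored, this bracket is an integral linear in $p$, with coefficients homogeneous of negative degree. It is a Killing vector, and hence zero. So the flow of $H'$ preserves $H$ and all the $F$, which contradicts their independence. \fin

\noindent
{\em Proof of Corollary 3.} On the space $\ell=1$, apply the proof of Theorem 2 to $({\cal U}-\cE)/\ell^2$ for generic $\cE$, with $\cK$ spanned by the kinetic parts of the given integrals. Then $\ell^{-2}\in\cV$. So $\ell=0$ is the logarithmic cone in the flat case, and a mirror otherwise. A time-like mirror excludes a logarithmic cone by Lemma 9, and it belongs to a single or to a double block. This gives the two forms in (i). Conversely, the kinetic parts in Proposition 1 do not depend on the coefficient of $\ell^{-2}$, and the $W$ are affine in it. Replacing $\cE$ by ${\cal H}$ gives $2N-2$ quadratic integrals on the whole phase space, independent together with ${\cal H}$. \fin

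Already on $\mathbf E^3$ the corollary goes beyond the five potentials of~\cite{Evans}. With $U(x,y)$ a double block, it also contains
\[
x^2+4y^2+9z^2,\qquad x^2+4y^2+16z^2+\frac{\beta}{x^2},\qquad \frac{\alpha}{r}+U(x,y),\qquad r^2+U(x,y).
\]
We do not claim that each of these is new as a superintegrable system. Commensurable oscillators, in particular, are classical~\cite{JH}. The point is that five quadratic integrals suffice for them, and that the list is now complete.

The proof also shows that $\cV$ consists of algebraic functions and always contains some $\ell^{-2}$. So every system considered here is St\"ackel equivalent, over $\C$, to one on a space of constant curvature, as was known for non-degenerate 3D systems~\cite{KKM}. Positivity of the metric enters in Lemma 4, Proposition 8, Lemma 10, Proposition 11 and Lemma 13, and the theorem makes no assertion for indefinite signature, for metrics that are not conformally flat, or for integrals of higher degree.

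\end{document}
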